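# Explicit two-sided expanders with unique-neighbor expansion d − O(d^{2/3})

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct strongly explicit $d$-regular bipartite graphs in which every set $S$ containing at most a $1/\mathrm{poly}(d)$ fraction of either side has at least $(d-14d^{2/3})|S|$ unique neighbors. Two-sided $(1-\varepsilon)$-lossless expansion is therefore attained at degree $O(\varepsilon^{-3})$, whereas the earlier construction uses degree exponential in $1/\varepsilon$. The result extends to every aspect ratio and, at the cost of a logarithmic factor in the loss, to sets of the optimal size. We also improve the trade-off that girth gives for polynomial-sized sets. The proofs are elementary and do not use Ramanujan graphs.

## 1. Introduction

Consider a $(d_L,d_R)$-biregular bipartite graph with sides $L$ and $R$. The degrees are constants, and throughout
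$$d=\min(d_L,d_R),\qquad \Delta=\max(d_L,d_R).$$
For a side $V\in\{L,R\}$ and $S\subseteq V$, let $\mathrm{UN}(S)$ be the set of vertices with exactly one neighbor in $S$. We say that $S$ has *loss at most* $\varepsilon$ if
$$|\mathrm{UN}(S)|\ge(1-\varepsilon)\,d_V|S|.$$
A family of graphs is *strongly explicit* if the neighbors of a vertex in an $n$-vertex member can be computed in time $\mathrm{polylog}(n)$.

### Previous results

**Linear-sized sets.** Hsieh, McKenzie, Mohanty and Paredes [HMMP] constructed two-sided expanders of arbitrary aspect ratio whose loss is bounded away from 1. Chen [Che] gave graphs that in addition have loss $1/2+\varepsilon$ on sets of size $n^{\Omega(1)}$. Hsieh, Lin, Mohanty, O'Donnell and Zhang [HLMOZ] obtained two-sided vertex expansion of about $3/5$ of the degree.

The best previous result is due to Hsieh, Lubotzky, Mohanty, Reiner and Zhang [HLMRZ]. For every $\varepsilon>0$ and aspect ratio $\beta$, they obtain loss $\varepsilon$ on both sides once the degrees exceed some $d_0(\varepsilon,\beta)$. Their theorem states no rate. The construction uses a cubical complex of dimension about $\varepsilon^{-2}$, with local size $D$ exponential in the dimension, and a gadget of degree $D^{\Omega(1)}$. As written, it therefore needs $d\ge\exp(\Omega(\varepsilon^{-2}))$. Holzman, Ilan, Reiner and Ta-Shma [HIRT] gave a strongly explicit, full-rank variant of it.

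Polynomial degree was known for *one-sided* expanders. At a fixed aspect ratio, Capalbo, Reingold, Vadhan and Wigderson [CRVW] reach degree $\tilde O(\varepsilon^{-3})$ with the optimal set size. Golowich [Gol] reaches degree $\tilde O(\varepsilon^{-2})$ for smaller linear-sized sets.

**Polynomial-sized sets.** Chen [Che] obtained two-sided loss $\varepsilon$ on sets of size $n^{1/3-\varepsilon}$ from graphs of large girth; see also [MM]. In a $d$-regular graph of girth $\frac43\log_d n$, the reduction in [Che, Theorem 3.5] guarantees about $(d-O(d^{3/t}))|S|$ unique neighbors for $|S|\le n^{1/t}$.

### New results

**Theorem 1.** For all integers $d_L,d_R\ge27$ there is a strongly explicit infinite family of simple $(d_L,d_R)$-biregular graphs with the following properties. Let $V$ be either side, $V'$ the other side, and $S\subseteq V$.

* **(a)** If $|S|\le\Delta^{-17}|V|$, then $S$ has loss at most $14\,d^{-1/3}$.
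* **(b)** Whatever its size, $S$ has loss at most $200\,d^{-1/3}\ln\Delta+120\,d_V|S|/|V'|$.

Consecutive graphs in the family have a constant size ratio. Each graph admits a free group action with a bounded number of orbits.

Part (a) implies the expansion guarantees of all three main theorems of [Che]. It improves on [HLMRZ] in two ways: the degree needed for loss $\varepsilon$ drops from exponential to $(14/\varepsilon)^3$, and it does not depend on the aspect ratio.

Part (b) gives loss $\varepsilon$ up to size $\varepsilon|V'|/(240d_V)$, simultaneously for all $\varepsilon\ge400d^{-1/3}\ln\Delta$. For $\varepsilon\le1/2$ this size is optimal up to a constant factor. Indeed, in any simple biregular graph, a random $s$-subset of $L$ has on average at most $d_Ls\,\bigl(1-\frac{s-1}{|L|-1}\bigr)^{d_R-1}$ unique neighbors, and $d_R/|L|=d_L/|R|$.

**Theorem 2.** For every integer $t\ge1$ there is a constant $C_t$ with the following property. For all $d_L,d_R\ge27$ there is a strongly explicit infinite family of simple $(d_L,d_R)$-biregular graphs in which every subset $S$ of a side $V$ with $|S|\le\Delta^{-17}|V|^{1/t}$ has loss at most $C_t\,d^{-t/(t+2)}\ln\Delta$.

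In the regular case, sets of size up to $\Omega_d(n^{1/t})$ thus expand by $d-O_t(d^{2/(t+2)}\log d)$. The exponent $2/(t+2)$ improves on $3/t$. It is also below the exponent $2/t$ that the girth reduction would give for graphs meeting the Moore bound.

### The idea and its sources

We color the edges with $k$ colors, so that the edges of each color stay inside cells of bounded size. We arrange two properties.

1. Any **two** colors together form components of bounded size.
2. A small set is almost never dense in the cells of **three** colors through the same point.

A collision between two edges involves at most two colors, so by the first property it occurs inside a bounded component. A union bound on a single constant-size graph then shows that sparse cells lose only $O(k^2)$ edges per vertex of $S$. By the second property, dense cells account for about $2d/k$ edges per vertex. Taking $k\approx d^{1/3}$ gives Theorem 1.

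Placing constant-size random gadgets in cells goes back to the line product of Alon and Capalbo [AC] and its tripartite form [HMMP]. The division into heavy and light cells follows [Gol, CRT, HMMP]. Our groups are a variant of those of Kaufman and Oppenheim [KO], and we analyze them by the method of angles between subspaces [DJ, EJ]. Lemma 5 is an approximate form of Finner's inequality [Fin].

The new ingredient is the combination of properties 1 and 2 with independently chosen gadgets. It replaces the spectral bound on collisions used in [HMMP, HLMOZ, HLMRZ], which forces the gadget degree to grow with the cell size.

We write $[n]=\{1,\dots,n\}$. In Sections 2 and 3 we fix an integer $k$ with $3\le k\le\Delta^{1/3}$. The *colors* are $0,\dots,k-1$.

## 2. The cells

### 2.1 The groups

Put $N=\binom k2\ge3$, and let $p$ be the least prime such that
$$\xi:=4Np^{-1/4}\le e^{-k}\Delta^{-6}.\tag{1}$$
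Put $\lambda=p^{-1/2}$, so that $\lambda\le1/4$.

For $m\ge2$, consider $N\times N$ matrices over $\mathbb F_p[z]/(z^m)$, with matrix units $E_{ab}$. Define
$$E_c=E_{c,c+1}\ \ (c<N),\qquad E_N=zE_{N,1},\qquad X_c=\{1+\gamma E_c:\gamma\in\mathbb F_p\}.$$
Each $X_c$ is a group of order $p$. For $I\subseteq[N]$, let $X_I$ be the group generated by the $X_c$ with $c\in I$. Let $\Gamma_m=X_{[N]}$, and let $\varphi:\Gamma_m\to\Gamma_2$ be reduction modulo $z^2$.

We view the index $c$ as the arc $c\to c+1$ of a directed $N$-cycle. Two indices are *adjacent* if they differ by $\pm1$ modulo $N$.

**Lemma 3.**

1. $\Gamma_m$ is the group of matrices of determinant 1 that are upper unitriangular modulo $z$.
2. If $I\ne[N]$, the entries of every matrix in $X_I$ have degree at most 1 in $z$. In particular, $\varphi$ is injective on $X_I$.
3. If $c,c'$ are adjacent, then $X_c,X_{c'}$ are the standard generating subgroups of a Heisenberg group of order $p^3$. Otherwise they commute.

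*Proof.* (1) Let $G$ be the group described. Clearly $\Gamma_m\le G$. Write $u_{ab}(f)=1+fE_{ab}$.

If a directed walk from $a$ to $b\ne a$ uses the arc $N\to1$ exactly $j$ times, then $u_{ab}(\gamma z^j)\in\Gamma_m$ for all $\gamma\in\mathbb F_p$. This follows by induction on the length of the walk: a walk of length at least 2 can be split at a vertex $h\notin\{a,b\}$, and $[u_{ah}(f),u_{hb}(f')]=u_{ab}(ff')$. Hence $u_{ab}(f)\in\Gamma_m$ whenever $a<b$ or $z\mid f$.

The diagonal entries of a matrix in $G$ are units. Row and column operations by the elements just obtained therefore reduce it to a diagonal matrix in $G$. For $z\mid f$, the same reduction takes $u_{a,a+1}(1)u_{a+1,a}(f)$ to $\mathrm{diag}(1,\dots,1+f,(1+f)^{-1},\dots,1)$. These matrices lie in $\Gamma_m$ and generate the diagonal subgroup of $G$.

(2) A nonzero product of matrices $E_c$ with $c\in I$ corresponds to a directed walk using only arcs in $I$. Since $I$ omits an arc, the walk uses $N\to1$ at most once.

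(3) We have $E_cE_{c'}=0$ unless $c'\equiv c+1\pmod N$. This gives commutation in the nonadjacent case. In the adjacent case, the generated group is $\{1+\gamma_1E_c+\gamma_2E_{c+1}+\gamma_3E_cE_{c+1}\}$. ∎

By part 1, an element of $\Gamma_m$ is specified by choosing all entries except the $(N,N)$ entry, subject only to the congruence condition. The determinant fixes the last entry. Thus
$$|\Gamma_m|=p^{\binom N2+(N^2-1)(m-1)},$$
and elements can be indexed and multiplied in time $\mathrm{poly}(m)$.

### 2.2 Averaging operators

Give $\Gamma_m$ the uniform probability measure. Let $P_I$ be the orthogonal projection of $L^2(\Gamma_m)$ that averages a function over each coset $gX_I$. Put $Q_c=P_{\{c\}}$.

**Lemma 4.** For all $I\subseteq[N]$ and $c\in[N]$, we have $\|Q_cP_I-P_{I\cup\{c\}}\|\le4\lambda$.

*Proof.* Put $D_a=1-Q_a$. If $a,b$ are not adjacent, then $D_a$ and $D_b$ commute, so $D_aD_b\succeq0$.

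Suppose $a,b$ are adjacent. Decompose $L^2(\Gamma_m)$, under right translation, into irreducible representations of the Heisenberg group $X_{\{a,b\}}$. On a one-dimensional representation, each of $Q_a,Q_b$ is 0 or 1.

Every other irreducible representation is $\mathbb C^{\mathbb F_p}$, with one subgroup acting by translations and the other by multiplication by the additive characters. There $Q_a$ and $Q_b$ project onto the lines spanned by the constant function and by a point mass. These unit vectors have inner product $\lambda$.

So in every case the nonzero eigenvalues of $D_a+D_b$ are at least $1-\lambda$, which means $(D_a+D_b)^2\succeq(1-\lambda)(D_a+D_b)$. We obtain
$$D_aD_b+D_bD_a\succeq-\lambda(D_a+D_b),\qquad\|Q_aQ_b-Q_bQ_a\|\le2\lambda.$$

Let $I'=I\cup\{c\}$ and $D=\sum_{a\in I'}D_a$. Each index has only two adjacent indices, so $D^2\succeq(1-2\lambda)D\succeq D/2$. The kernel of $D$ is the range of $P_{I'}$. Hence $D\succeq(1-P_{I'})/2$.

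Now let $g=Q_cP_If$, so that $P_{I'}g=P_{I'}f$. For $a\in I'$, we have $D_ag=0$ unless $a$ is adjacent to $c$. If it is adjacent, then $D_ag=(Q_cQ_a-Q_aQ_c)P_If$. Therefore
$$\|g-P_{I'}f\|^2\le2\langle g,Dg\rangle=2\sum_{a\in I'}\|D_ag\|^2\le16\lambda^2\|f\|^2.\qquad∎$$

From now on, **identify $[N]$ with the set of unordered pairs of distinct colors**, in any fixed way. For a color $i$ and a pair $c$, define
$$I_i=\{c'\in[N]:i\notin c'\},\qquad K_i=X_{I_i},\qquad W_c=X_{[N]\setminus\{c\}}.$$
If $c=\{i,j\}$, then $K_i,K_j\le W_c$, and $\varphi$ is injective on $W_c$. This will give property 1 of the introduction. The next two lemmas give property 2.

**Lemma 5.** Let $\Lambda$ be a set of at least three colors. For $i\in\Lambda$, let $g_i:\Gamma_m\to[0,1]$ be constant on each coset $gK_i$, with $\mathbb Eg_i\le\nu$. Then
$$\mathbb E\prod_{i\in\Lambda}\sqrt{g_i}\ \le\ \prod_{i\in\Lambda}\sqrt{\mathbb Eg_i}+\xi\nu.$$

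*Proof.* For $0\le c\le N$, put
$$g_{i,c}=P_{I_i\cup\{1,\dots,c\}}\,g_i,\qquad\Phi_c=\mathbb E\prod_{i\in\Lambda}\sqrt{g_{i,c}}.$$
Then $\Phi_0$ is the left side, and $\Phi_N=\prod_i\sqrt{\mathbb Eg_i}$. Averaging preserves means and keeps values in $[0,1]$.

Fix $c\ge1$. If the color $i$ is not in the pair $c$, then $g_{i,c-1}=Q_cg_{i,c-1}=g_{i,c}$. So at most two factors of the product in $\Phi_{c-1}$ vary on a coset of $X_c$. Cauchy–Schwarz on each coset gives
$$\Phi_{c-1}\le\mathbb E\prod_{i\in\Lambda}\sqrt{Q_cg_{i,c-1}}.$$

For the at most two colors $i\in\Lambda\cap c$, replace $a=Q_cg_{i,c-1}$ by $b=g_{i,c}$, one at a time. Lemma 4 gives $\mathbb E|a-b|^2\le16\lambda^2\nu$. Let $G$ be the product of the other factors. There are at least two of them, so $0\le G\le1$ and, by Cauchy–Schwarz, $\mathbb EG\le\nu$.

Since $|\sqrt a-\sqrt b|\le|a-b|^{1/2}$, Hölder's inequality bounds the cost of a replacement by
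$$\mathbb E\bigl[|a-b|^{1/2}G\bigr]\le\bigl(\mathbb E|a-b|^2\bigr)^{1/4}\bigl(\mathbb EG^{4/3}\bigr)^{3/4}\le2\sqrt\lambda\,\nu.$$
Thus $\Phi_{c-1}\le\Phi_c+4p^{-1/4}\nu$. Summing over $c$ finishes the proof. ∎

### 2.3 Few colors are heavy

For a positive integer $M$, put $F_m=\Gamma_m\times[M]$. An *$i$-cell* is a set $gK_i\times[M]$. For each color $i$, the $i$-cells partition $F_m$.

**Lemma 6.** Let $U\subseteq F_m$ have density $\mu>0$, and let $\delta>0$. For $f\in F_m$, let $h(f)$ be the number of colors $i$ such that $U$ has density greater than $\delta$ in the $i$-cell of $f$.

* **(a)** If $\mu\le\Delta^{-16}$ and $\delta\ge\Delta^{-4}$, then at most $|U|/\Delta$ points $f$ have $h(f)\ge3$.
* **(b)** If $\delta\ge7\mu$, then the mean $\bar h$ of $h$ over $U$ is at most $2\ln(2/\mu)$.

*Proof.* Let $H_i$ be the union of the $i$-cells in which $U$ has density greater than $\delta$, and let $\eta_i$ be the density of $H_i$. We may regard $\mathbf 1_{H_i}$ as a function on $\Gamma_m$. Since $\delta|H_i|\le|U\cap H_i|$, we have
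$$\eta_i\le\mu/\delta,\qquad\sum_i\eta_i\le\mu\bar h/\delta.$$

(a) Apply Lemma 5 to three of the indicators, with $\nu=\mu/\delta\le\Delta^{-12}$. The intersection of any three of the $H_i$ has density at most $(\sqrt\nu+\xi)\nu\le2\Delta^{-2}\mu$. There are $\binom k3\le\Delta/6$ triples, which gives the claim.

(b) Apply Lemma 5 to all colors, with $g_i=\exp(2\cdot\mathbf 1_{H_i}-2)$ and $\nu=1$, and multiply by $e^k$. By (1) and $e^2-1<7$,
$$\mathbb Ee^h\le\prod_i(1+7\eta_i)^{1/2}+1\le2\exp\Bigl(\tfrac72\sum_i\eta_i\Bigr)\le2e^{\bar h/2}.$$
Jensen's inequality on $U$ gives $\mathbb Ee^h\ge\mu e^{\bar h}$. Hence $e^{\bar h/2}\le2/\mu$. ∎

## 3. The graphs

### 3.1 Construction

Let $A=[d_R]$ and $B=[d_L]$ be the sets of left and right *types*. Fix any map $\chi$ from $A\times B$ to the colors.

A *seed* is a family $(\pi_{\alpha\beta})_{\alpha\in A,\beta\in B}$ of permutations of $F_2$ such that $\pi_{\alpha\beta}$ maps each $\chi(\alpha,\beta)$-cell to itself.

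Extend $\varphi$ to a map $F_m\to F_2$ by the identity on $[M]$. By Lemma 3, it maps each $i$-cell bijectively onto an $i$-cell. Let $\pi^{(m)}_{\alpha\beta}(f)$ be the unique point in the $\chi(\alpha,\beta)$-cell of $f$ that reduces to $\pi_{\alpha\beta}(\varphi(f))$. This defines a permutation of $F_m$.

The graph $Z_m$ has sides $L=A\times F_m$ and $R=B\times F_m$. For all $\alpha,\beta,f$, it has an edge of color $\chi(\alpha,\beta)$ joining
$$(\alpha,f)\quad\text{and}\quad\bigl(\beta,\pi^{(m)}_{\alpha\beta}(f)\bigr).$$
Every vertex has exactly one neighbor of each type on the other side. So $Z_m$ is simple and $(d_L,d_R)$-biregular.

The integer $M$ and the seed will not depend on $m$. The seed is thus a fixed finite table, found once by exhaustive search like the gadgets in earlier constructions.

To evaluate $\pi^{(m)}_{\alpha\beta}(g,a)$, look up $\pi_{\alpha\beta}(\varphi(g),a)=(g',a')$. Read $\varphi(g)^{-1}g'$ as a matrix $\kappa$ over $\mathbb F_p[z]/(z^m)$ with entries of degree at most 1, and output $(g\kappa,a')$. The inverse permutation is evaluated in the same way. Hence the family is strongly explicit.

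Consecutive sizes have ratio $p^{N^2-1}$. Left multiplication by $\ker\varphi$ is a free action by graph automorphisms, and the number of orbits does not depend on $m$.

### 3.2 Choosing the seed

We give the definitions for the left side. The right side is symmetric.

A *port* is a pair $x=(v,i)$ of a left vertex and a color. Its edges are the edges of color $i$ at $v$, and its type is the type of $v$. A *block* is a set of ports
$$\{((\alpha,f),i):f\in C\},$$
where $\alpha$ is a type and $C$ is an $i$-cell. The blocks partition the ports.

A *threshold vector* is a vector $\delta=(\delta_\alpha)_{\alpha\in A}$ whose entries are multiples of $\Delta^{-3}$ in $(0,1]$. For a set $T$ of ports and $x\in T$, let $\sigma(x)$ be the density of $T$ in the block of $x$. If $x$ has type $\alpha$ and $\sigma(x)\le\delta_\alpha$, we call $x$, its block and its edges *light*. Otherwise they are *heavy*.

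A *wedge* is a pair of distinct edges with the same right endpoint. Their left endpoints have different types, so the two edges belong to different blocks.

Let $J$ be a set of one or two colors. A *$J$-packing for $T$* is a family of pairwise edge-disjoint wedges such that, in each wedge:

* both edges belong to ports of $T$;
* at least one edge is light;
* the set of colors of the two edges is exactly $J$.

For $i\in J$, define $i^*$ by $J=\{i,i^*\}$, so that $i^*=i$ if $|J|=1$. For a port $x$ of type $\alpha$ and color $i\in J$, put
$$\tau_J(x)=\sum_{\beta:\,\chi(\alpha,\beta)=i}\ \ \sum_{\alpha':\,\chi(\alpha',\beta)=i^*}\delta_{\alpha'}.$$
For every left vertex $v$, this definition gives
$$\sum_i\sum_{J\ni i}\tau_J((v,i))=d_L\|\delta\|_1.\tag{2}$$

**Lemma 7.** For every sufficiently large $M$ there is a seed such that the following holds in $Z_2$, on both sides. Let $\delta$ be a threshold vector, let $\theta\in\{e,\Delta\}$, and let $J$ be a set of one or two colors. Let $T$ be any set of ports with colors in $J$. Then every $J$-packing for $T$ has at most $\sum_{x\in T}b_J(x)$ wedges, where
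$$b_J(x)=4+\frac{2\theta\,\tau_J(x)+12\ln\Delta}{\ln\theta}.$$

*Proof.* Choose the restriction of each $\pi_{\alpha\beta}$ to each $\chi(\alpha,\beta)$-cell uniformly and independently. The inverse permutations have the same distribution, so the estimates below apply to both sides.

**Step 1: an exponential moment.** Fix $\delta,\theta,J$ and a nonempty $T$. Give a port $x\in T$ of type $\alpha$ the weight
$$w(x)=\ln\theta+\max\{0,\ln(\delta_\alpha/\sigma(x))\}\ \ge1.$$
The weight is constant on each block. Order the blocks meeting $T$ with the heavy blocks first, followed by the light blocks in nondecreasing order of weight. Break ties by a fixed rule. Weights are nondecreasing along the whole order, and the order does not depend on the seed.

Call an edge of a light port of $T$ a *repeat* if it forms a wedge of color set $J$ with an edge of a port of $T$ in an earlier block. Give each repeat the weight of its port, and let $Y$ be the total weight of the repeats. We claim that
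$$\mathbb Ee^Y\le\exp\Bigl(\theta\sum_{x\in T}\tau_J(x)\Bigr).\tag{3}$$

Expose the edges block by block. Consider a light block $\mathcal B$ with type $\alpha'$, color $j$, cell $C$, density $\sigma$ and weight $w$. Note that $e^w\sigma=\theta\delta_{\alpha'}$. For each $\beta$ with $\chi(\alpha',\beta)=j$, let $n(\mathcal B,\beta)$ be the number of vertices of $\{\beta\}\times C$ that are hit by an edge of color $j^*$ from a port of $T$ in an earlier block.

The edges from $T\cap\mathcal B$ to type $\beta$ end in a uniformly random subset of $\{\beta\}\times C$ of density $\sigma$. These subsets are independent of the past, and independent for different $\beta$. Any $r$ given vertices all lie in such a subset with probability at most $\sigma^r$.

The factor that these edges contribute to $e^Y$ is
$$\prod_y\bigl(1+(e^w-1)\mathbf 1[y\text{ lies in the subset}]\bigr),$$
where $y$ runs over the $n(\mathcal B,\beta)$ vertices already hit. Expanding the product, we see that its conditional expectation is at most
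$$(1+e^w\sigma)^{n(\mathcal B,\beta)}\le\exp\bigl(\theta\delta_{\alpha'}n(\mathcal B,\beta)\bigr).$$
Taking conditional expectations successively gives
$$\mathbb E\exp\Bigl(Y-\theta\sum_{\mathcal B,\beta}\delta_{\mathrm{type}(\mathcal B)}\,n(\mathcal B,\beta)\Bigr)\le1.$$

Now take an edge of color $i$ from a port of $T$, ending at $(\beta,f)$. It can contribute to $n(\mathcal B,\beta)$ only if $\mathcal B$ has color $i^*$, its cell contains $f$, and its type $\alpha'$ satisfies $\chi(\alpha',\beta)=i^*$. There is one such block for each such $\alpha'$. So the last sum is always at most $\sum_{x\in T}\tau_J(x)$. This proves (3).

**Step 2: a union bound.** By (3) and Markov's inequality, the bound
$$Y\le\sum_{x\in T}\Bigl(\theta\,\tau_J(x)+2\ln\frac e{\sigma(x)}\Bigr)\tag{4}$$
fails with probability at most $\prod_{x\in T}(\sigma(x)/e)^2$. This expression factors over blocks. Every block has size $D\ge M$, and
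$$\sum_{s=1}^D\binom Ds\Bigl(\frac s{eD}\Bigr)^{2s}\le\sum_{s=1}^D\Bigl(\frac s{eD}\Bigr)^s\le\frac1D\sum_{s\ge1}se^{-s}\le\frac1M.$$
There are at most $\Delta k|\Gamma_2|$ blocks. So the probability that (4) fails for some nonempty $T$ is at most
$$(1+1/M)^{\Delta k|\Gamma_2|}-1,$$
which tends to 0 as $M\to\infty$.

The number of choices of $\delta$, $\theta$, $J$ and the side does not depend on $M$. For large $M$, we can therefore fix a seed for which (4) always holds.

**Step 3: peeling.** Take a $J$-packing for a nonempty $T$. Let $q(x)$ be the number of its wedges that use an edge of the port $x$. In each wedge, the later edge is a repeat, and its port has the larger weight. Since the wedges are edge-disjoint,
$$\sum_{x\in T}q(x)w(x)\le2Y.$$
By (4), some $x\in T$ satisfies
$$q(x)w(x)\le2\theta\,\tau_J(x)+4\ln(e/\sigma(x)).$$
Since $\delta_\alpha\ge\Delta^{-3}$, we have $\ln(e/\sigma(x))\le w(x)+3\ln\Delta$. Also $w(x)\ge\ln\theta$. Hence $q(x)\le b_J(x)$.

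Delete $x$ and the wedges that use it. Densities do not increase, so the remaining wedges form a $J$-packing for $T\setminus\{x\}$. The numbers $b_J$ do not depend on $T$, so induction on $|T|$ completes the proof. ∎

Fix such an $M$ and such a seed.

### 3.3 Collisions in $Z_m$

For $S\subseteq L$, define light and heavy using the set of all ports of vertices in $S$. An edge from $S$ is *shared* if its right endpoint has another neighbor in $S$. Thus
$$|\mathrm{UN}(S)|=d_L|S|-\#\{\text{shared edges}\}.$$

**Proposition 8.** Let $m\ge2$, and let $S$ be any set of left vertices of $Z_m$.

* **(a)** If every $\delta_\alpha$ equals $\Delta^{-3}$, at most $49k^2|S|$ light edges are shared.
* **(b)** For any threshold vector $\delta$, at most $\bigl(48k^2\ln\Delta+17d_L\|\delta\|_1\bigr)|S|$ light edges are shared.

The symmetric statements hold on the right.

*Proof.* Suppose a right vertex receives at least two edges from $S$, of which $r\ge1$ are light. At this vertex choose $\max(1,\lfloor r/2\rfloor)\ge r/3$ edge-disjoint wedges of edges from $S$, each containing a light edge. Let $\mathcal W$ be the family of all chosen wedges. The number of shared light edges is at most $3|\mathcal W|$.

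Fix a set $J$ of one or two colors, and a pair $c\supseteq J$. Partition $F_m$ into the sets $\Omega=gW_c\times[M]$. For $i\in J$ we have $K_i\le W_c$, so each $\Omega$ is a union of $i$-cells. Hence every wedge with color set $J$ has the $F_m$-coordinates of all three of its vertices in a single $\Omega$.

The map $\varphi$ is injective on $\Omega$. It takes cells bijectively to cells, and edges to edges of the same color. Let $T_\Omega$ be the set of ports of $S$ that lie over $\Omega$ and have color in $J$. Then $\varphi(T_\Omega)$ has the same block densities as $T_\Omega$. The wedges of $\mathcal W$ over $\Omega$ with color set $J$ therefore map injectively to a $J$-packing for $\varphi(T_\Omega)$ in $Z_2$. By Lemma 7, there are at most $\sum_{x\in T_\Omega}b_J(x)$ of them.

Sum over $\Omega$ and $J$. There are $k^2$ pairs $(i,J)$ with $i\in J$, so (2) gives
$$3|\mathcal W|\le3\Bigl(4k^2+\frac{2\theta d_L\|\delta\|_1+12k^2\ln\Delta}{\ln\theta}\Bigr)|S|.$$
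For (a), take $\theta=\Delta$ and note that $\theta d_L\|\delta\|_1\le1$. For (b), take $\theta=e$. ∎

## 4. Proof of Theorem 1

Use the graphs $Z_m$ with
$$k=\max\{3,\lceil d^{1/3}/4\rceil\},\qquad\chi(\alpha,\beta)=(\alpha+\beta)\bmod k.$$
Explicitness, the size ratio and the group action were established in Section 3.1.

If $d\le14^3$, both loss bounds are trivial. We may therefore assume $d>14^3$, so that
$$d^{1/3}/4\le k\le d^{1/3}/3.$$

By symmetry, consider $S\subseteq L$. Each port has at most $\lceil d_L/k\rceil$ edges. Put
$$S_\alpha=\{f:(\alpha,f)\in S\},\qquad\mu_\alpha=\frac{|S_\alpha|}{|F_m|},\qquad\rho=\sum_\alpha\mu_\alpha=\frac{d_R|S|}{|L|}=\frac{d_L|S|}{|R|}.$$
The number of heavy ports at a vertex $(\alpha,f)\in S$ is the quantity $h(f)$ of Lemma 6, for the set $S_\alpha$ and the threshold $\delta_\alpha$.

**(a)** Take every $\delta_\alpha=\Delta^{-3}$. We have $\mu_\alpha\le\rho\le\Delta^{-16}$. By Lemma 6(a), at most $|S|/\Delta$ vertices of $S$ have three or more heavy ports, and these vertices have at most $|S|$ edges in total. So there are at most $(2\lceil d_L/k\rceil+1)|S|$ heavy edges.

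Adding the bound of Proposition 8(a), we find that the loss is at most
$$\frac2k+\frac{3+49k^2}{d_L}\le\frac2k+\frac{50k^2}d\le\Bigl(8+\frac{50}9\Bigr)d^{-1/3}<14\,d^{-1/3}.$$

**(b)** We may assume $\rho\le1/120$, since otherwise the bound is trivial. Let $\delta_\alpha$ be the least positive multiple of $\Delta^{-3}$ that is at least $7\mu_\alpha$. This is a threshold vector, and $\|\delta\|_1\le7\rho+\Delta^{-2}$.

Consider the mean number of heavy ports over a nonempty $S_\alpha$. If $\mu_\alpha\le\Delta^{-16}$, it is at most $2+k/\Delta\le3$ by Lemma 6(a). Otherwise it is at most $2\ln(2\Delta^{16})\le33\ln\Delta$ by Lemma 6(b).

Since $\lceil d_L/k\rceil\le5d_Ld^{-1/3}$, the heavy edges form at most a $165\,d^{-1/3}\ln\Delta$ fraction of the edges from $S$. By Proposition 8(b), the loss is at most
$$165\,d^{-1/3}\ln\Delta+\frac{48k^2\ln\Delta}d+17(7\rho+\Delta^{-2})\le200\,d^{-1/3}\ln\Delta+120\rho.\qquad∎$$

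## 5. Proof of Theorem 2

Let $k=\max\{3,\lfloor d^{1/(t+2)}\rfloor\}$. For $s\in[t]$, let $\chi_s(\alpha,\beta)$ be the $s$-th least significant base-$k$ digit of $\alpha+\beta$. Apply Section 3 to each $\chi_s$ with a common $M$. This gives graphs $Z^1,\dots,Z^t$, defined by permutations $\pi^s_{\alpha\beta}$ of $F=F_m$.

Let $Z$ have sides $L=A\times F^t$ and $R=B\times F^t$, with edges joining
$$(\alpha,f_1,\dots,f_t)\quad\text{and}\quad\bigl(\beta,\pi^1_{\alpha\beta}(f_1),\dots,\pi^t_{\alpha\beta}(f_t)\bigr).$$
As $m$ varies, these graphs form a strongly explicit family of simple $(d_L,d_R)$-biregular graphs. Each projection $Z\to Z^s$ is a covering map.

By symmetry, consider $S\subseteq L$ with $|S|\le\Delta^{-17}|L|^{1/t}$. Then $|S|\le\Delta^{-16}|F|$.

**Thin ports.** Fix $s$. For a left vertex $v$ of $Z^s$, let $\omega(v)$ be the number of its preimages in $S$. For $\ell\ge1$, let $S_\ell=\{v:\omega(v)\ge\ell\}$, so that $\sum_\ell|S_\ell|=|S|$.

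Call a port $(v,i)$ with $\omega(v)\ge1$ *thin* if the ports of $S_{\omega(v)}$ have density at most $\Delta^{-4}$ in its block. The edges of a thin port are also called thin. We need two facts.

* **(i)** Thin ports have density at most $\Delta^{-4}$ in every block. Indeed, if $(v,i)$ is a thin port in the block with $\omega(v)$ minimal, then all thin ports in the block are ports of $S_{\omega(v)}$.
* **(ii)** At most $|S|/\Delta$ vertices of $S$ project to a vertex with three or more non-thin ports. Indeed, at threshold $\Delta^{-4}$, such a vertex $v$ has at least three heavy colors with respect to $S_\ell$, for every $\ell\le\omega(v)$. Apply Lemma 6(a) to each type in each $S_\ell$, and sum.

Call an edge of $Z$ from $S$ *$s$-thin* if its image in $Z^s$ is thin.

**Edges that are thin in no factor.** The vertices in (ii), over all $s$, have at most $t|S|$ edges. At any other vertex of $S$, an edge that is thin in no factor has one of at most $2^t$ color vectors $(\chi_1,\dots,\chi_t)$. Each color vector occurs on at most $\lceil d_L/k^t\rceil$ edges at that vertex. So the number of edges from $S$ that are thin in no factor is at most
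$$\bigl(t+2^t\lceil d_L/k^t\rceil\bigr)|S|.\tag{5}$$

**Shared thin edges.** We claim that for each $s$, at most $300k^2(\ln\Delta)|S|$ of the $s$-thin edges are shared.

First let $T$ be any set of left vertices of $Z^s$. We show that
$$\#\{\text{thin edges from }T\text{ that are shared with respect to }T\}\le50k^2|T|.\tag{6}$$
Proposition 8(a) bounds those that are light for $T$ by $49k^2|T|$. In a block that is heavy for $T$, the ports of $T$ have density greater than $\Delta^{-3}$. By (i), they outnumber the thin ports there by a factor of at least $\Delta$. All ports in a block have equally many edges, so the heavy blocks contain at most $d_L|T|/\Delta\le|T|$ thin edges. This proves (6).

Now let $vy$ be a thin edge of $Z^s$, with $v$ on the left. It has $\omega(v)$ lifts starting in $S$, and their right endpoints are distinct. A lift is shared only if its endpoint is adjacent to a vertex of $S$ lying over another neighbor $v'$ of $y$. Each vertex over $v'$ has exactly one neighbor over $y$. So the number of shared lifts is at most
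$$\min\Bigl\{\omega(v),\sum_{v'\sim y,\ v'\ne v}\omega(v')\Bigr\}.$$

Let $a(vy)$ be this minimum with the sum restricted to those $v'$ with $\omega(v')\ge\omega(v)/\Delta^2$. The omitted terms total at most $\omega(v)/\Delta$ for each edge $vy$. Hence the number of shared $s$-thin edges is at most
$$|S|+\sum_{vy\text{ thin}}a(vy).\tag{7}$$

For each $\ell\ge1$, form a random set $T_\ell$ of left vertices of $Z^s$ as follows. Include each $v$ independently, with probability $\min\{1,\omega(v)/\ell\}$ if $\ell\le\Delta^2\omega(v)$, and with probability 0 otherwise. Bounding a harmonic sum gives
$$\sum_\ell\mathbb E|T_\ell|\le(1+2\ln\Delta)|S|.$$

Suppose $\ell\le a(vy)$. Then $v\in T_\ell$ with certainty. Every $v'$ in the restricted sum satisfies $\ell\le\omega(v)\le\Delta^2\omega(v')$, so the inclusion probabilities of these vertices add up to at least 1. Thus $vy$ is shared with respect to $T_\ell$ with probability at least $1-1/e>1/2$.

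Apply (6) to $T_\ell$, take expectations, and sum over $\ell$. This gives
$$\sum_{vy\text{ thin}}a(vy)\le100k^2(1+2\ln\Delta)|S|.$$
Together with (7), this proves the claim.

**Conclusion.** By (5) and the claim, the loss of $S$ is at most
$$\frac{2^t}{k^t}+\frac{t+2^t+300\,t\,k^2\ln\Delta}{d}.$$
Since $\frac12d^{1/(t+2)}\le k\le3d^{1/(t+2)}$, this is at most $C_t\,d^{-t/(t+2)}\ln\Delta$. ∎

## 6. Limitations

Random $d$-regular graphs have expansion $d-O(1)$ on small linear-sized sets, and we do not reach this. The exponent $2/3$ is tight for the graphs of Theorem 1: for the bounded set $A\times W_c\times[M]$, every edge with a color in $c$ is shared.

The seed size and the preprocessing time do not depend on the number of vertices, but they grow very quickly with $\Delta$. The results therefore concern constant degrees, and they are incomparable with the growing-degree, polynomially unbalanced expanders of [CGRZ].
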